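\documentclass[reqno,oneside]{amsart}
\usepackage{hyperref}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathptmx}

\newcommand{\mmp}{\mathbb{P}}
\newcommand{\me}{\mathbb{E}}
\newcommand{\mn}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\sq}{sq}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assertion}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Nested occupancy scheme in arithmetic environment]{On the nested occupancy scheme in arithmetic environment and a conjecture of Erd\H{o}s, Granville, Pomerance and Spiro}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nested occupancy scheme generated by uniform stick-breaking has an arithmetic counterpart, the Pratt tree. Its first level boxes are the prime factors of a random integer $n\leq x$, and a box labelled $p$ is divided according to the prime factors of $p-1$. The fragmentations of different boxes are no longer independent. We prove, without any unproved hypothesis, a law of large numbers for this scheme: the sum of a bounded function of the label over all boxes is asymptotic to a constant multiple of $\log n$ for almost all $n$. In particular, the number of iterations of Euler's function needed to pass from $n$ to $1$ has normal order $\alpha\log n$ for a constant $\alpha$. This was conjectured in 1990 by Erd\H{o}s, Granville, Pomerance and Spiro, who deduced it from a form of the Elliott--Halberstam conjecture. We also find the asymptotics of the number of prime chains below $x$, and prove a multidimensional central limit theorem for the numbers of boxes in the intermediate levels $j\to\infty$, $j=o((\log\log x)^{1/2})$.
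\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

A nested occupancy scheme in random environment, introduced by Bertoin \cite{Bertoin}, is a hierarchy of boxes obtained by repeated fragmentation of a unit mass. The root box has weight $1$. A box of weight $w$ is divided into boxes of weights $wP_1,wP_2,\ldots$, where $(P_i)_{i\in\mn}$ is a random probability vector attached to that box. A ball starts at the root and chooses at each step a sub-box with probability proportional to its weight. The boxes at distance $j$ from the root form the $j$th level. The vectors attached to different boxes are normally independent and identically distributed, and the basic example is {\it stick-breaking}
\begin{equation}\label{stick}
P_i=W_1\cdots W_{i-1}(1-W_i),\quad i\in\mn,
\end{equation}
with independent copies $W_1,W_2,\ldots$ of a $(0,1)$-valued random variable $W$.

Suppose that $N$ balls are thrown. The number of occupied boxes was studied in \cite{GI} for the {\it early} levels ($j$ fixed), in \cite{Bertoin,IM,Joseph} for the {\it late} levels ($j$ of order $\log N$), and in \cite{BI,BDI,IMS} for {\it intermediate} levels. Under \eqref{stick}, Iksanov, Marynych and Samoilenko \cite{IMS} proved a central limit theorem for $j\to\infty$, $j=o((\log N)^{1/2})$, by reducing the problem to counting the boxes of weight at least $1/N$. The number of such boxes in all levels together grows linearly in $N$, by Nerman's law of large numbers for general branching processes \cite{Nerman}. All these results rest on independence.

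The present paper deals with a scheme in which independence is not available. Given $n\in\mn$, divide the root into boxes labelled by the prime factors $p$ of $n$, repeated according to multiplicity, with proportions $\log p/\log n$. Divide each box labelled $p$ into boxes labelled by the prime factors $r$ of $p-1$, with proportions $\log r/\log(p-1)$. Boxes labelled $2$ are not divided. We call this the {\it arithmetic environment}. Apart from multiplicities, the underlying tree is the one used by Pratt \cite{Pratt} to certify primality. If $n$ is uniformly distributed on $\{1,\ldots,x\}$, then the first level weights, in size-biased order, converge in distribution to \eqref{stick} with uniform $W$, see \cite{DG}. Ford, Konyagin and Luca \cite{FKL} proposed the corresponding independent scheme as a model for the whole tree. A box labelled $p$ has weight comparable to $\log p/\log n$, so that $\log n$ plays the role of $N$.

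Whether Nerman's law holds in the arithmetic environment is an old question. Let $k(n)$ be the number of iterations of Euler's function $\varphi$ needed to pass from $n$ to $1$. By an observation of Shapiro \cite{Shapiro}, $k(n)$ differs by at most $1$ from the number of boxes labelled $2$. Pillai \cite{Pillai} showed in 1929 that $k(n)/\log n$ has lower limit $1/\log 3$ and upper limit $1/\log 2$. Erd\H{o}s and Graham \cite{EG} asked whether this ratio has a limit distribution and whether it is almost always close to a constant. Erd\H{o}s, Granville, Pomerance and Spiro \cite{EGPS} conjectured that $k(n)\sim\alpha\log n$ on a set of density one, and proved this assuming a strong form of the Elliott--Halberstam conjecture; see also Problem B41 in \cite{Guy}. We know of no earlier unconditional proof that even the mean of $k(n)/\log n$ converges.

The purpose of this article is to prove the conjecture unconditionally. It is a special case of Theorem \ref{main}, our main result, which is a law of large numbers for boxes counted with an arbitrary bounded characteristic. We also show that the central limit theorem of \cite{IMS} holds in the arithmetic environment, in the same range of levels.

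The difficulty is that the large prime factors of $p-1$ might lie in a thin set of atypical primes. Sieve methods exclude this only up to a constant factor per level, and the factors multiply over at least $\log\log x$ levels or so. We therefore do not try to find the fragmentation law. Instead we show that a ball forgets its starting point. Think of a prime as having {\it rarity} $R$ if it belongs to a specified set of relative density $e^{-R}$. When a box splits into substantial parts, its rarity is shared among them. Rarity can be built up only along a long chain of boxes of almost equal weights. Such a chain, however, sheds a fixed proportion of its weight into many small boxes, and these cannot all be rare. It follows that a small power of the rarity is a Lyapunov function. The proof is then completed as in Harris' ergodic theorem, in the form given by Hairer and Mattingly \cite{HM}. The idea of controlling long chains by a sieve of growing dimension is taken from the bound for the height of the Pratt tree in \cite{FKL}.

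Several questions are left open. We do not treat individual levels beyond $j=o((\log\log x)^{1/2})$, and we do not determine the height, which is conjectured in \cite{FKL} to have normal order $e\log\log n$. The exponent $c$ in our error term is effective but very small, so that the true order of the fluctuations of $k(n)$ is not identified.

\section{Main results}\label{sect:results}

The letters $p,q,r,\ell$ always denote primes, and $\pi(x)$ is the number of primes up to $x$. For a function $\psi$ on the primes, let $Z_\psi(n)$ be the sum of $\psi$ over the labels of all boxes, other than the root, in the scheme generated by $n$. Equivalently, $Z_\psi$ is the completely additive function which satisfies
\begin{equation}\label{recZ}
Z_\psi(p)=\psi(p)+Z_\psi(p-1).
\end{equation}

\begin{thm}\label{main}
There exist constants $c,C>0$ and positive numbers $\alpha_2,\alpha_3,\alpha_5,\ldots$ with $\sum_\ell\alpha_\ell<\infty$ which have the following property. If $|\psi|\leq 1$ and $\alpha(\psi):=\sum_\ell\alpha_\ell\psi(\ell)$, then, for all $x\geq 3$,
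\begin{equation}\label{eq:main}
\frac1x\sum_{n\leq x}\big|Z_\psi(n)-\alpha(\psi)\log n\big|+\frac1{\pi(x)}\sum_{p\leq x}\big|Z_\psi(p)-\alpha(\psi)\log p\big|\leq C(\log x)^{1-c}.
\end{equation}
\end{thm}

A {\it prime chain} is a finite sequence of primes $p_1,\ldots,p_j$, $j\geq1$, in which $p_i$ divides $p_{i+1}-1$ for all $i<j$. It is shown in \cite{FKL} that the number of prime chains with $p_j\leq x$ is of order $x$.

\begin{cor}\label{cor}
{\rm (a)} We have $\sum_{n\leq x}|k(n)-\alpha_2\log n|=O(x(\log x)^{1-c})$. In particular, $\alpha_2\log n$ is both the normal order and the average order of $k(n)$.

\noindent {\rm (b)} The number of prime chains with $p_j\leq x$ is $\beta x+O(x(\log x)^{-c})$ for a constant $\beta>0$.
\end{cor}

\begin{rem}
The label of a box determines the whole subtree below it. Hence Theorem \ref{main} says that, for almost all $n$, the subtree below a uniformly chosen box has a deterministic limit distribution. Taking $\psi(\ell)=\log(\ell/(\ell-1))$, for which $Z_\psi(n)=\log n$, we obtain the normalization $\sum_\ell\alpha_\ell\log(\ell/(\ell-1))=1$.
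\end{rem}

Now let $N_j(n)$ be the number of boxes in the $j$th level. The symbol ${\overset{{\rm f.d.d.}}\longrightarrow}$ stands for weak convergence of finite-dimensional distributions.

\begin{thm}\label{clt}
Let $\mathbf n$ be uniformly distributed on $\{1,\ldots,x\}$ and put $t:=\log\log x$. Let $j=j(x)\in\mn$ satisfy $j\to\infty$ and $j=o(t^{1/2})$ as $x\to\infty$. Then $\me N_j(\mathbf n)\sim t^j/j!$ and
\begin{equation}\label{eq:clt}
\bigg(\frac{j^{1/2}(\lfloor ju\rfloor-1)!\,\big(N_{\lfloor ju\rfloor}(\mathbf n)-\me N_{\lfloor ju\rfloor}(\mathbf n)\big)}{t^{\lfloor ju\rfloor-1/2}}\bigg)_{u>0}~{\overset{{\rm f.d.d.}}\longrightarrow}~\bigg(\int_{[0,\,\infty)}e^{-uy}{\rm d}B(y)\bigg)_{u>0},
\end{equation}
where $B$ is a standard Brownian motion.
\end{thm}

\begin{rem}
The normalization and the limit in \eqref{eq:clt} are those of Theorem 2.1 in \cite{IMS} for uniform $W$, with $\log x$ balls. Central limit theorems of this kind for the early levels go back to the Erd\H{o}s--Kac theorem and to its versions for the number of prime factors of $\varphi(n)$ \cite{EP} and of a fixed iterate of $\varphi$ \cite{BKW}.
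\end{rem}

\section{Estimates for a Markov chain on the primes}\label{sect:chain}

Let $v_r(n)$ be the exponent of $r$ in $n$. For a function $h$ on the primes put $h[n]:=\sum_r v_r(n)h(r)$. Also, put $\sq(n):=n/\prod_{r\mid n}r$. We write $a\ll b$ for $a=O(b)$. Implied constants, and constants $C$ without an index, may change from line to line and are absolute unless stated otherwise. Mertens' estimates for $\sum_{p\leq x}1/p$ and $\sum_{p\leq x}\log p/p$ are used without mention.

Fix a small absolute constant $\eta\in(0,1/4]$, to be specified in Lemma \ref{lem:length}. Let $p\geq5$. Since $1-\eta>1/2$, the boxes of the scheme generated by $p$ whose labels exceed $p^{1-\eta}$ lie on a single path. List their labels as $q_0<q_1<\cdots<q_m=p$, where $m=m(p)\geq0$, and write
$$q_h=a_hq_{h-1}+1,\quad 1\leq h\leq m.$$
Then $a_h\geq2$ and $a_1\cdots a_m<p^\eta$, so that $m\leq\log p$. The boxes which branch off this path are labelled by the prime factors of
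$$\hat p:=(q_0-1)a_1\cdots a_m=p\prod_{h=0}^m(1-1/q_h).$$
All of these prime factors are at most $p^{1-\eta}$, and
\begin{equation}\label{hat}
1-4p^{-3/4}\leq \frac{\log\hat p}{\log p}\leq 1.
\end{equation}
Let $(X_n)_{n\geq0}$ be the Markov chain which jumps from $p\geq5$ to $r$ with probability $v_r(\hat p)\log r/\log\hat p$ and is absorbed at $2$ and $3$. Up to the error in \eqref{hat}, it describes a ball which is observed each time it leaves a path of the above kind. We write $\mmp_p$ and $\me_p$ when $X_0=p$. For $i\in\mathbb{Z}$ put
$$Y_i:=(1-\eta)^{-i},\quad z_i:=e^{Y_i},\quad \cB_i:=\{p: z_{i-1}<p\leq z_i\},\quad \tau_i:=\inf\{n\geq 0: X_n\leq z_i\}.$$
Note that $Y_{i+d}=Y_iY_d$, and that each jump takes the chain to a block $\cB_i$ with a smaller index.

Call $p\in\cB_i$ {\it regular} if $m(p)\leq Y_i^{1/2}$ and $\sum_{h=0}^{m(p)}\log\sq(q_h-1)\leq Y_i^{3/4}$. Put $\chi(p):=(\log p)^{-1/4}$ if $p$ is regular and $\chi(p):=1$ otherwise. This quantity will bound the error made in one jump.

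Rarity is formalized as follows. Put $B_0:=1+e^{1/4}\sup_i\sum_{p\in\cB_i}1/p<\infty$. A function $R$ on the primes is {\it admissible} if
\begin{equation}\label{adm}
\frac14\leq R(p)\leq\frac12(\log p)^{1/2}\quad\text{for all }p\qquad\text{and}\qquad \sum_{p\in\cB_i}\frac{e^{R(p)}}{p}\leq B_0\quad\text{for all }i.
\end{equation}
The admissible functions form a convex set which contains the constant $1/4$. For $\gamma\in(0,1)$ put
$$\Lambda_i^R(p):=R(p)^\gamma\Big(\frac{Y_i}{\log p}\Big)^{\gamma/4}.$$
Theorem \ref{main} will follow from the next two results, which are a drift condition and a minorization condition.

\begin{thm}\label{drift}
There exist constants $\gamma\in(0,1)$, $c_0>0$ and $C_0\geq1$ such that the following holds for all large $i$. Every admissible function can be redefined on the primes exceeding $z_i$ in such a way that the resulting function $R$ is admissible and, for every prime $p$,
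\begin{equation}\label{eq:drift}
\me_p\Lambda_i^R(X_{\tau_i})+c_0Y_i^{\gamma/4}\,\me_p\sum_{n<\tau_i}\chi(X_n)\leq\Lambda_i^R(p)+C_0.
\end{equation}
\end{thm}

\begin{thm}\label{minor}
With $\gamma$ as in Theorem \ref{drift}, there exist constants $L_0>0$ and $\kappa\in(0,1)$ such that the following holds for all large $i$. For every set $G$ of primes not exceeding $z_i$ with $\sum_{r\in G}1/r\geq L_0$, there is an admissible function $R$ such that
$$\mmp_p\{X_{\tau_i}\in G\}\geq\kappa\,\frac{\log\min G}{Y_i}\quad\text{whenever}\quad\Lambda_i^R(p)\leq\kappa.$$
\end{thm}

The rest of the paper is arranged as follows. Section \ref{sect:aux} contains the sieve estimates. Theorems \ref{drift} and \ref{minor} are proved in Sections \ref{sect:drift} and \ref{sect:minor}. Theorem \ref{main} and Corollary \ref{cor} are derived in Section \ref{sect:main}, and Theorem \ref{clt} in Section \ref{sect:clt}. The classical results that we use are collected in the Appendix.

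\section{Auxiliary tools}\label{sect:aux}

The Brun--Titchmarsh inequality and its two-dimensional analogue state that, uniformly in $M\in\mn$ and $N\geq1$,
\begin{equation}\label{BT}
\#\{b\leq N: Mb+1\text{ is prime}\}\ll\frac{M}{\varphi(M)}\frac{N}{\log 2N},\qquad \#\{r\leq N: Mr+1\text{ is prime}\}\ll\frac{M}{\varphi(M)}\frac{N}{(\log 2N)^2}.
\end{equation}
Both follow from Lemma \ref{sieve}. Define the {\it class} of $b\in\mn$ as the least $y\in\{1,2,4,8,\ldots\}$ with $\log b\leq y$. Thus $y\leq1+2\log b$. By \eqref{BT} and partial summation, uniformly in $M$, in $y$ and in $u>0$,
\begin{equation}\label{BTlog}
\sum_{\substack{b\text{ of class }y\\ Mb+1\text{ prime}}}\frac1b\ll\frac{M}{\varphi(M)},\qquad \sum_{\substack{\log r\geq u\\ Mr+1\text{ prime}}}\frac1r\ll\frac{M}{\varphi(M)u}.
\end{equation}
We shall also use the bounds $\varphi(ab)\geq\varphi(a)\varphi(b)$ and $\sum_{b\leq e^y}1/\varphi(b)\ll y$ for $y\geq1$.

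In the rest of this section $Y=Y_i$ and $i$ is large. Let $1\leq m\leq Y^{1/2}+1$, let $\mathbf k=(k_1,\ldots,k_m)\in\mn^m$, and let $\mathbf y=(y_1,\ldots,y_m)$ be a vector of classes. Denote by $\cC(\mathbf k,\mathbf y)$ the set of tuples $(q_0,b_1,\ldots,b_m)$ such that $\log q_0>Y/4$, each $b_h$ is of class $y_h$, and the numbers $q_0$ and $q_h:=k_hb_hq_{h-1}+1$, $1\leq h\leq m$, are all primes not exceeding $e^Y$. Put
$$\xi(y):=m(y+Y^{1/4})/Y.$$
The next lemma estimates these sets in two ways. The first bound allows an arbitrary weight on $q_0$, and the second gains from small multipliers. It is essential that the loss in both is only exponential in $m$.

\begin{lemma}\label{lem:chain}
For every function $H\geq0$ on the primes,
\begin{align}
\sum_{\cC(\mathbf k,\mathbf y)}\frac{H(q_0)}{q_0b_1\cdots b_m}&\leq C^m\prod_{h=1}^m\frac{k_h}{\varphi(k_h)}\sum_{Y/4<\log q\leq Y}\frac{H(q)}{q},\label{chainB}\\
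\sum_{\cC(\mathbf k,\mathbf y)}\frac{1}{q_0b_1\cdots b_m}&\leq C^m\prod_{h=1}^m\frac{k_h}{\varphi(k_h)}\,\xi(y_h).\label{chainA}
\end{align}
\end{lemma}
\begin{proof}
To obtain \eqref{chainB}, sum over $b_m,\ldots,b_1$ in this order, using the first bound in \eqref{BTlog} with $M=k_hq_{h-1}$ and the inequality $q_{h-1}/\varphi(q_{h-1})\leq2$.

We turn to \eqref{chainA}. Fix $b_1,\ldots,b_m$ which occur in some element of $\cC(\mathbf k,\mathbf y)$. Define linear forms $L_h(v)=A_hv+D_h$ by $L_0(v):=v$ and $L_h:=k_hb_hL_{h-1}+1$. Then $A_h,D_h\leq e^Y$. Let $\nu(\ell)$ be the number of residues modulo $\ell$ at which one of $L_0,\ldots,L_m$ vanishes. Either $\nu(\ell)\leq m+1$ or $\nu(\ell)=\ell$. Put
$$\zeta:=\exp\Big(\frac{Y}{32(m+1)}\Big),\qquad \zeta_0:=Y^4,$$
so that $\zeta_0<\zeta$. The range of $q_0$ is covered by $O(Y)$ intervals $(N,2N]$ with $N\geq e^{Y/4}$, and all $q_h$ exceed $\zeta$. By Lemma \ref{sieve},
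\begin{equation}\label{q0}
\sum_{q_0}\frac1{q_0}\ll Y\prod_{\ell\leq\zeta}\Big(1-\frac{\nu(\ell)}{\ell}\Big).
\end{equation}

The ratios $D_h/A_h=\sum_{1\leq g\leq h}1/A_g$ are strictly increasing in $h$. Hence $\Delta:=A_m\prod_{g<h}(A_gD_h-A_hD_g)$ is a positive integer with $\log\Delta\ll m^2Y\ll Y^2$. If $\ell\nmid\Delta$, then $\nu(\ell)=m+1$. Since $\Delta$ has $O(Y^2)$ prime factors,
\begin{equation}\label{largeprimes}
\prod_{\zeta_0<\ell\leq\zeta}\Big(1-\frac{\nu(\ell)}{\ell}\Big)\leq\exp\Big(-(m+1)\sum_{\zeta_0<\ell\leq\zeta}\frac1\ell+O\Big(\frac{mY^2}{\zeta_0}\Big)\Big)\leq\Big(\frac{C\log\zeta_0}{\log\zeta}\Big)^{m+1}.
\end{equation}

The product over $\ell\leq\zeta_0$ equals the proportion of residues $v$ modulo $\Pi:=\prod_{\ell\leq\zeta_0}\ell$ for which all $L_h(v)$ are coprime to $\Pi$. We sum this proportion, with weight $1/(b_1\cdots b_m)$, over all $b_h\leq e^{y_h}$. Fix $v$ and $b_1,\ldots,b_{h-1}$ such that $L_{h-1}(v)$ is coprime to $\Pi$. The condition on $L_h(v)$ forbids one residue class of $b_h$ modulo each $\ell\leq\zeta_0$ with $\ell\nmid k_h$. Apply Lemma \ref{sieve} for $b_h>\zeta_0^8$ and the trivial bound for smaller $b_h$. This shows that the sum of $1/b_h$ over the permitted values is
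$$\ll\log\zeta_0+\frac{k_h}{\varphi(k_h)}\frac{y_h}{\log\zeta_0}\ll\frac{k_h}{\varphi(k_h)}\frac{y_h+Y^{1/4}}{\log\zeta_0}.$$
We use this for $h=m,\ldots,1$ and then average over $v$, which gives the factor $\varphi(\Pi)/\Pi\ll1/\log\zeta_0$. Together with \eqref{q0} and \eqref{largeprimes}, this bounds the left-hand side of \eqref{chainA} by
$$C^{m+1}\frac{Y}{\log\zeta}\prod_{h=1}^m\frac{k_h}{\varphi(k_h)}\frac{y_h+Y^{1/4}}{\log\zeta}.$$
Since $Y/\log\zeta=32(m+1)$, inequality \eqref{chainA} follows.
\end{proof}

Let $\cY_m$ be the set of vectors of classes with $y_1+\cdots+y_m\leq3\eta Y$. If $b_1\cdots b_m\leq e^{\eta Y}$, then the vector of classes of $b_1,\ldots,b_m$ belongs to $\cY_m$. For $\varepsilon\in(0,1]$ and $Y$ large in terms of $\eta$ and $\varepsilon$,
\begin{equation}\label{profiles}
\sum_{\mathbf y\in\cY_m}\prod_{h=1}^m\xi(y_h)^\varepsilon\leq\Big(e\sum_{y\leq Y}\xi(y)^\varepsilon e^{-my/(3\eta Y)}\Big)^m\leq(C_\varepsilon\eta^\varepsilon)^m,
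\end{equation}
where $y$ runs over powers of $2$ and $C_\varepsilon$ depends only on $\varepsilon$. For the first inequality, multiply each term by $\exp(m-m\sum_hy_h/(3\eta Y))\geq1$. For the second, use $\xi(y)^\varepsilon\leq(my/Y)^\varepsilon+(2Y^{-1/4})^\varepsilon$. The first summand contributes at most $C_\varepsilon\eta^\varepsilon$, and the second contributes $O(Y^{-\varepsilon/4}\log Y)$.

For $\delta\in(0,1/3)$, call $p\in\cB_i$ {\it $\delta$-thin} if $m=m(p)\geq1$ and $\log a_h<\delta Y/m$ for at least $m/2$ indices $h$.

\begin{lemma}\label{lem:length}
The constant $\eta$ can be chosen so that, for all large $i$,
\begin{equation}\label{length}
\sum_{p\in\cB_i,\ m(p)\geq m}\frac1p\leq e^{-2m}\quad\text{for }1\leq m\leq Y^{1/2}+1,\qquad \sum_{p\in\cB_i\text{ not regular}}\frac1p\leq e^{-Y^{1/2}}.
\end{equation}
Further, for every $K\geq1$ there exists $\delta\in(0,1/3)$ such that, for all large $i$,
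\begin{equation}\label{thin}
\sum_{p\in\cB_i\ \delta\text{-thin},\ m(p)=m}\frac1p\leq e^{-(K+1)m}\quad\text{for }1\leq m\leq Y^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
All primes on the path of $p\in\cB_i$ have logarithm larger than $(1-\eta)^2Y>Y/4$. If $m(p)\geq m$, then the top $m$ links of the path form an element of $\cC((1,\ldots,1),\mathbf y)$ for some $\mathbf y\in\cY_m$. This element determines $p$, and $p$ exceeds the product of its entries. By \eqref{chainA} and \eqref{profiles} with $\varepsilon=1$, the first sum in \eqref{length} is at most $(C\eta)^m$, where $C$ does not depend on $\eta$. We fix $\eta$ so that $C\eta\leq e^{-2}$.

In particular, the primes with $m(p)>Y^{1/2}$ contribute at most $e^{-2Y^{1/2}}$ to the second sum. For the other primes note that $\sq(q_h-1)=\sq(a_h)$ for $h\geq1$, because $q_{h-1}>a_h$. Thus
$$\sum_{p\in\cB_i,\ m(p)=m}\frac1p\prod_{h=0}^m\sq(q_h-1)^{1/3}\leq\Big(\sum_{a\leq e^Y}\frac{\sq(a)^{1/3}}{a}\Big)^{m+1}\leq(CY)^{m+1},$$
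where the sum over $a$ is bounded by its Euler product. By Markov's inequality, the irregular primes with $m(p)\leq Y^{1/2}$ contribute at most $\exp(O(Y^{1/2}\log Y)-Y^{3/4}/3)$. This proves \eqref{length}.

If $p$ is $\delta$-thin and $Y$ is large, then $\xi(y_h)\leq3\delta$ for at least $m/2$ indices, where $y_h$ is the class of $a_h$. Hence $\prod_h\xi(y_h)\leq(3\delta)^{m/4}\prod_h\xi(y_h)^{1/2}$. By \eqref{chainA} and \eqref{profiles} with $\varepsilon=1/2$, the sum in \eqref{thin} is at most $(C\delta^{1/4})^m$. It remains to take $\delta$ small.
\end{proof}

The last lemma of this section expresses the fact that sub-boxes share the rarity of their parent. For a given prime $p$ write $w_r:=\log r/\log p$, and for an admissible $R$ put
$$S(p):=\sum_r v_r(\hat p)\,w_r^{1/2}R(r).$$

\begin{lemma}\label{lem:exp}
For every $\theta\in(0,1)$ there exists $C_1>0$ such that, for all large $i$ and all admissible $R$,
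$$\sum_{p\in\cB_i,\ m(p)=m}\frac{e^{\theta^2S(p)}}{p}\leq e^{C_1(m+1)},\quad 0\leq m\leq Y^{1/2}.$$
\end{lemma}
\begin{proof}
In this proof constants may depend on $\theta$, but not on $R$. The variable $k$ runs over the positive integers without prime factors larger than $e^Y$. Put
$$\lambda(k):=\prod_{r\mid k}2\Big(\frac{\log r}{Y}\Big)^{1/2},\qquad H(a):=\sum_{k\mid a}\lambda(k)e^{\theta R[k]}.$$
By convexity, $e^{ws}\leq1+we^s$ for $w\in[0,1]$. Therefore, for $p\in\cB_i$ and $a\leq p$,
\begin{equation}\label{expand}
\exp\Big(\theta\sum_rv_r(a)w_r^{1/2}R(r)\Big)\leq\prod_{r\mid a}\big(1+w_r^{1/2}e^{\theta v_r(a)R(r)}\big)\leq H(a).
\end{equation}
The first condition in \eqref{adm} gives $e^{R(r)}\leq0.8r$. Using the second condition block by block we obtain
\begin{equation}\label{euler}
\sum_k\frac{\lambda(k)e^{R[k]}}{\varphi(k)}\leq\exp\Big(C\sum_{r\leq e^Y}\Big(\frac{\log r}{Y}\Big)^{1/2}\frac{e^{R(r)}}{r}\Big)\ll1.
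\end{equation}

\noindent {\sc Step 1}. We show that
\begin{equation}\label{onestep}
\sum_{Y/4<\log q\leq Y}\frac{H(q-1)}{q}\ll1.
\end{equation}
For a class $y\leq2Y$ and $\sigma\in[0,1]$, let $\Sigma_y(\sigma)$ be the sum of $\lambda(k)e^{\sigma R[k]}/(kb)$ over the pairs $(k,b)$ such that $b$ is of class $y$ and $kb+1$ is a prime in $(e^{Y/4},e^Y]$. By \eqref{BTlog} and \eqref{euler}, $\Sigma_y(1)\ll1$. We claim that $\Sigma_y(0)\ll y/Y$.

For $y\geq Y/16$ this follows from $\Sigma_y(0)\leq\Sigma_y(1)$. For $y<Y/16$ we have $\log k\geq Y/8$. Write $k=rk'$, where $r$ is the largest prime factor of $k$, and let $\Omega(k')$ be the number of prime factors of $k'$ counted with multiplicity. Then $\lambda(k)\leq2\lambda(k')$ and $\log r\geq Y/(8(\Omega(k')+1))$. The second bound in \eqref{BTlog}, with $M=k'b$, gives
$$\Sigma_y(0)\ll\frac1Y\sum_{b\leq e^y}\frac1{\varphi(b)}\sum_{k'}\frac{\lambda(k')(\Omega(k')+1)}{\varphi(k')}\ll\frac yY.$$
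Here we used \eqref{euler} and $\Omega(k')+1\ll e^{\Omega(k')/4}\leq e^{R[k']}$. By H\"older's inequality, $\Sigma_y(\theta)\leq\Sigma_y(1)^\theta\Sigma_y(0)^{1-\theta}\ll(y/Y)^{1-\theta}$. Summation over $y$ proves \eqref{onestep}.

\noindent {\sc Step 2}. By \eqref{expand}, and since $\theta^2\leq\theta$,
$$e^{\theta^2S(p)}\leq H(q_0-1)^\theta\prod_{h=1}^mH(a_h).$$
As $H\geq1$, the case $m=0$ follows from \eqref{onestep}. For $m\geq1$, expand each $H(a_h)$ and write $a_h=k_hb_h$. The sum in the lemma is then at most
$$\sum_{\mathbf y\in\cY_m}\ \sum_{\mathbf k}\ \sum_{\cC(\mathbf k,\mathbf y)}\frac1{q_0}\prod_{h=1}^m\frac{\lambda(k_h)}{k_hb_h}\ \Big(H(q_0-1)\prod_{h=1}^me^{R[k_h]}\Big)^\theta.$$
Fix $\mathbf y$ and consider the two inner sums. If the exponent $\theta$ of the last bracket is replaced by $1$, they are at most $C^m$, by \eqref{chainB}, \eqref{euler} and \eqref{onestep}. If it is replaced by $0$, they are at most $C^m\prod_h\xi(y_h)$, by \eqref{chainA} and \eqref{euler}. By H\"older's inequality the inner sums are at most $C^m\prod_h\xi(y_h)^{1-\theta}$. An application of \eqref{profiles} with $\varepsilon=1-\theta$ completes the proof.
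\end{proof}

\section{Proof of Theorem \ref{drift}}\label{sect:drift}

The constants are chosen in the following order. Put $\theta:=(1-\eta)^{1/16}$ and take $C_1$ from Lemma \ref{lem:exp}. Choose $K\geq1$ with $1+(C_1+1)/K\leq\theta^{-1}$, and take $\delta$ from \eqref{thin}. Put $C_2:=\theta^{-2}(C_1+2)$. Finally, choose $\gamma\in(0,1)$ so small that
\begin{equation}\label{gamma}
(1-\delta/4)^{1-\gamma}C_2^\gamma<1.
\end{equation}

\noindent {\sc Step 1}. We redefine $R$ successively on the blocks $\cB_{i+1},\cB_{i+2},\ldots$ Suppose that $\cB=\cB_{i'}$ is the next block, and put $Y:=Y_{i'}$. For $p\in\cB$ the quantity $S(p)$ involves only the values of $R$ on lower blocks. With $m=m(p)$, put
$$u(p):=\begin{cases}\max\big\{m,\ \theta^2S(p)-(C_1+1)m,\ Km\,\mathbf 1_{\{p\text{ is }\delta\text{-thin}\}}\big\},&\text{if }p\text{ is regular},\\ Y^{1/2},&\text{otherwise}.\end{cases}$$
Bound the exponential of the maximum by a sum and then sum over $m$. Lemmas \ref{lem:length} and \ref{lem:exp} give $\sum_{p\in\cB}e^{u(p)}/p\leq e^{C_3}$ for an absolute constant $C_3>0$. Define
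$$R(p):=\max\Big\{\frac14,\ \min\Big\{u(p)-C_3,\ \frac12(\log p)^{1/2}\Big\}\Big\},\quad p\in\cB.$$
Since $e^{R(p)}\leq e^{1/4}+e^{u(p)-C_3}$, the function $R$ remains admissible, with the same constant $B_0$. For large $i$, every irregular $p\in\cB$ has $R(p)=\frac12(\log p)^{1/2}$. Hence, whether $p$ is regular or not,
\begin{equation}\label{chi}
\chi(p)\ll R(p)^\gamma(\log p)^{-\gamma/4}.
\end{equation}

\noindent {\sc Step 2}. We show that, for absolute constants $\rho<1$ and $C$,
\begin{equation}\label{J}
J(p):=\sum_rv_r(\hat p)\,w_r\big(w_r^{-1/4}R(r)\big)^\gamma\leq\rho R(p)^\gamma+C,\quad p\in\cB.
\end{equation}
Recall that $\sum_rv_r(\hat p)w_r\leq1$ and that $w_r^{1/4}\leq(1-\eta)^{1/4}=\theta^4$ for $r\mid\hat p$.

If $R(p)=\frac12(\log p)^{1/2}$, then \eqref{adm} gives $w_r^{-1/4}R(r)\leq w_r^{1/4}R(p)\leq\theta^4R(p)$, and \eqref{J} follows. Otherwise $p$ is regular and $u:=u(p)\leq R(p)+C_3$. It then suffices to prove that $J(p)\leq\rho u^\gamma+C$. We distinguish two cases.

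{\it Short paths: $m\leq u/K$.} Here $\theta^2S(p)\leq u+(C_1+1)m\leq\theta^{-1}u$. By Jensen's inequality,
$$J(p)\leq\Big(\sum_rv_r(\hat p)w_r^{3/4}R(r)\Big)^\gamma\leq(\theta^4S(p))^\gamma\leq\theta^\gamma u^\gamma.$$

{\it Long paths: $m>u/K$.} Here $m\geq1$, and $p$ is not $\delta$-thin, for otherwise $u\geq Km$. Also $m\leq u$, whence $S(p)\leq C_2u$. More than $m/2$ indices $h$ satisfy $\log a_h\geq\delta Y/m$. At most $m/4$ indices satisfy $\log a_h>Y/m$, because $\sum_h\log a_h\leq Y/4$. So at least $m/4$ of the numbers $\log a_h$ lie in $[\delta Y/m,Y/m]$. The prime factors of the corresponding $a_h$ have $w_r\leq2/m$, and the sum of their $w_r$, counted with multiplicity, is at least $\delta/4$. Apply H\"older's inequality separately to these prime factors of $\hat p$ and to the remaining ones:
$$J(p)\leq\big((2/m)^{1/4}S(p)\big)^\gamma+(1-\delta/4)^{1-\gamma}S(p)^\gamma\leq Cu^{3\gamma/4}+(1-\delta/4)^{1-\gamma}C_2^\gamma u^\gamma.$$
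In view of \eqref{gamma}, this is at most $\rho u^\gamma+C$ for suitable $\rho<1$ and $C$. Thus \eqref{J} holds.

\noindent {\sc Step 3}. Put $\rho':=(1+\rho)/2$. For large $i$ and $p>z_i$, relations \eqref{hat} and \eqref{J} give
$$\me_p\Lambda_i^R(X_1)=\frac{\log p}{\log\hat p}\Big(\frac{Y_i}{\log p}\Big)^{\gamma/4}J(p)\leq\rho'\Lambda_i^R(p)+C\Big(\frac{Y_i}{\log p}\Big)^{\gamma/4}.$$
By \eqref{chi}, $(1-\rho')\Lambda_i^R(p)\geq c_0Y_i^{\gamma/4}\chi(p)$ for an absolute $c_0>0$. Hence
$$\me_p\Lambda_i^R(X_1)+c_0Y_i^{\gamma/4}\chi(p)\leq\Lambda_i^R(p)+C\Big(\frac{Y_i}{\log p}\Big)^{\gamma/4}.$$
We sum this inequality along the chain up to the time $\tau_i$, which is bounded for a given starting point. Since $\log X_{n+1}\leq(1-\eta)\log X_n$,
$$\sum_{n<\tau_i}\Big(\frac{Y_i}{\log X_n}\Big)^{\gamma/4}\leq\sum_{d\geq0}(1-\eta)^{d\gamma/4}<\infty.$$
This proves \eqref{eq:drift} for $p>z_i$. For $p\leq z_i$ we have $\tau_i=0$, and \eqref{eq:drift} is trivial. \qed

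\section{Proof of Theorem \ref{minor}}\label{sect:minor}

Define $U$ by $U^\gamma=2C_0$, and choose $d\in\mn$ with $\frac14(Y_d/2)^{1/4}\geq U$. Call a prime $q\leq z_{i+d}$ {\it good} if $q>z_i^2$ and $q-1$ has a prime factor in $G$. Put $R(q):=U$ if $z_i^2<q\leq z_{i+d}$ and $q$ is not good, and $R(q):=1/4$ for all other primes.

We check that $R$ is admissible if $L_0$ is a large enough constant and $i$ is large. Let $N\geq z_i$. Apply Lemma \ref{sieve} with $\zeta=N^{1/16}$, forbidding the class $0$ modulo every $\ell\leq\zeta$ and also the class $1$ if $\ell\in G$. Since $\sum_{\zeta<\ell\leq z_i}1/\ell\ll1$, there are $O(e^{-L_0}N/\log N)$ primes $q\in(N,2N]$ such that $q-1$ has no prime factor in $G$. So the primes with $R(q)=U$ contribute $O(e^{U-L_0})$ to each sum in \eqref{adm}. This is at most $1$ for a suitable $L_0$. The first condition in \eqref{adm} holds for large $i$.

By the choice of $d$, every prime $q\leq z_{i+d}$ which is not good satisfies $\Lambda_{i+d}^R(q)\geq U^\gamma=2C_0$. Redefine $R$ above $z_{i+d}$ according to Theorem \ref{drift}, and put $\kappa:=1/(4Y_d)$. If $\Lambda_i^R(p)\leq\kappa$, then $\Lambda_{i+d}^R(p)=Y_d^{\gamma/4}\Lambda_i^R(p)\leq1/4$. By \eqref{eq:drift} and Markov's inequality,
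$$\mmp_p\{X_{\tau_{i+d}}\text{ is not good}\}\leq\frac{1/4+C_0}{2C_0}\leq\frac58.$$
If $q$ is good and $r\in G$ divides $q-1$, then $r<q^{1/2}$, so that $r$ divides $\hat q$. Hence the chain jumps from $q>z_i$ directly into $G$ with probability at least $(\log\min G)/(Y_iY_d)$. The Markov property completes the proof. \qed

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{sect:main}

Both results will be derived from the following proposition.

\begin{assertion}\label{general}
There is a constant $c\in(0,1)$ with the following property. Let $F$ be a real function on the primes such that
\begin{equation}\label{F}
|F(p)|\leq\log p\quad\text{and}\quad|F(p)-F[p-1]|\leq1+\log\sq(p-1)\quad\text{for all }p.
\end{equation}
Then there exists $\alpha\in[-1,1]$ such that the function $D(p):=|F(p)-\alpha\log p|$ satisfies, for $x\geq3$,
\begin{equation}\label{D}
\sum_{p\leq x}\frac{D(p)}{p}\ll(\log x)^{1-c}\qquad\text{and}\qquad\sum_{p\leq x}D(p)\ll x(\log x)^{-c}.
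\end{equation}
\end{assertion}
\begin{proof}
Put $f(p):=F(p)/\log p$, so that $|f|\leq1$. We have $\me_pf(X_1)=F[\hat p]/\log\hat p$ and
\begin{equation}\label{tele}
F(p)-F[\hat p]=\sum_{h=0}^{m(p)}\big(F(q_h)-F[q_h-1]\big).
\end{equation}
For regular $p$ the right-hand side is $O((\log p)^{3/4})$. In view of \eqref{hat}, we conclude that $|f(p)-\me_pf(X_1)|\leq C_4\chi(p)$ for all $p\geq5$ and an absolute constant $C_4$. Consequently, for large $i$,
\begin{equation}\label{harm}
|f(p)-\me_pf(X_{\tau_i})|\leq C_4\,\me_p\sum_{n<\tau_i}\chi(X_n).
\end{equation}

\noindent {\sc Step 1}. Choose $d_1\in\mn$ such that the sum of $1/r$ over $z_{i-d_1}<r\leq z_i$ is at least $2L_0$ for all large $i$. Put $\kappa_1:=\kappa/Y_{d_1}$ and $\varepsilon:=\kappa_1/(4C_0)$, and choose $d_2\in\mn$ with $4Y_{d_2}^{-\gamma/4}\leq\varepsilon$. Say that a triple $(i,a,A)$ is {\it valid} if $\varepsilon Ac_0Y_i^{\gamma/4}\geq C_4$ and there is an admissible $R$ such that
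\begin{equation}\label{valid}
|f(q)-a|\leq A\big(1+\varepsilon\Lambda_i^R(q)\big)\quad\text{for all }q\leq z_i.
\end{equation}
We claim that if $i$ is large and $(i,a,A)$ is valid, then $(i+d_2,a',A')$ is valid for $A':=(1-\kappa_1/4)A$ and some $a'$ with $|a'-a|\leq A$.

Redefine $R$ above $z_i$ according to Theorem \ref{drift}. Among the primes in $(z_{i-d_1},z_i]$, either those with $f(r)\leq a$ or those with $f(r)\geq a$ form a set $G$ with $\sum_{r\in G}1/r\geq L_0$. By symmetry we may assume that $f\leq a$ on $G$. Let $\tilde R$ be the function provided by Theorem \ref{minor}. Then, for every prime $p$,
$$\mmp_p\{X_{\tau_i}\in G\}\geq\kappa_1\big(1-\Lambda_i^{\tilde R}(p)/\kappa\big)\geq\kappa_1-\Lambda_i^{\tilde R}(p).$$
For $q\leq z_i$ we have $f(q)-a\leq A(1-\mathbf 1_G(q)+\varepsilon\Lambda_i^R(q))$. We insert this and the lower bound from \eqref{valid} into \eqref{harm}. By the condition on $A$, the right-hand side of \eqref{harm} is absorbed by the second term in \eqref{eq:drift}. Thus, for every prime $p$,
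$$-A\big(1+\varepsilon C_0+\varepsilon\Lambda_i^R(p)\big)\leq f(p)-a\leq A\big(1-\kappa_1+\Lambda_i^{\tilde R}(p)+\varepsilon C_0+\varepsilon\Lambda_i^R(p)\big).$$
With $a':=a-\kappa_1A/2$ this gives
$$|f(p)-a'|\leq A\big(1-\kappa_1/4+\Lambda_i^R(p)+\Lambda_i^{\tilde R}(p)\big).$$
The function $R':=(R+\tilde R)/2$ is admissible. By concavity of $s\mapsto s^\gamma$,
$$\Lambda_i^R+\Lambda_i^{\tilde R}\leq2\Lambda_i^{R'}=2Y_{d_2}^{-\gamma/4}\Lambda_{i+d_2}^{R'}\leq\frac\varepsilon2\Lambda_{i+d_2}^{R'}.$$
Since $A'\geq A/2$, we obtain \eqref{valid} for the new triple, and also $A'Y_{i+d_2}^{\gamma/4}\geq AY_i^{\gamma/4}$. The claim is proved.

\noindent {\sc Step 2}. The triple $(i_0,0,A_0)$ is valid, with $R=1/4$, if $i_0$ and $A_0$ are large absolute constants. Step 1 produces valid triples $(i_n,a^{(n)},A_n)$ with $i_n=i_0+nd_2$ and $A_n=(1-\kappa_1/4)^nA_0$. Thus $A_n\ll Y_{i_n}^{-2c}$ for an absolute $c\in(0,1/2)$. The numbers $a^{(n)}$ converge to a limit $\alpha$, and $|a^{(n)}-\alpha|\ll A_n$. For admissible $R$, summing over blocks and using $R^\gamma\leq e^R$, we get $\sum_{q\leq z_i}(1+\Lambda_i^R(q))\log q/q\ll Y_i$. Hence \eqref{valid} gives
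\begin{equation}\label{Dlog}
\sum_{p\leq x}\frac{D(p)}{p}\ll(\log x)^{1-2c}
\end{equation}
for $x=z_{i_n}$, and then for all $x\geq3$ by monotonicity. Since $|f|\leq1$, this also shows that $|\alpha|\leq1$.

\noindent {\sc Step 3}. It remains to prove the second bound in \eqref{D} for large $x$. Put $\sigma:=(\log x)^{-c}$. By \eqref{F},
$$D(p)\leq2+\sum_{r^v\mid p-1}\big(D(r)+\mathbf 1_{\{v\geq2\}}\log r\big),$$
where the sum is over prime powers and each term is at most $3\log r$. We sum over $p\leq x$. By \eqref{BT}, a prime power $r^v\leq x^{1-\sigma}$ divides $p-1$ for $O(x/(r^v\sigma\log x))$ primes $p\leq x$. So these prime powers contribute $O(x\sigma^{-1}(\log x)^{-2c})$, by \eqref{Dlog}. The larger prime powers with $v\geq2$ contribute $O(x^{3/4})$. Finally, by \eqref{BT}, the number of $p\leq x$ of the form $br+1$ with $r>x^{1-\sigma}$ is
$$\ll\sum_{b\leq x^\sigma}\frac{x}{\varphi(b)(\log x)^2}\ll\frac{\sigma x}{\log x},$$
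so the corresponding terms contribute $O(\sigma x)$. The total is $O(x(\log x)^{-c})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z_1$ correspond to $\psi=1$. Then $Z_1(p)\leq2\log_2p-1$. This is clear for $p=2,3$, and it follows by induction for larger $p$, because $p-1$ then has at least two prime factors counted with multiplicity. Hence $|Z_\psi(p)|\leq3\log p$, and by \eqref{recZ} the function $Z_\psi/3$ satisfies \eqref{F}. Proposition \ref{general} provides a number $\alpha(\psi)$ for which the second term in \eqref{eq:main} is $O((\log x)^{1-c})$. So is the first term, because by additivity it is at most $\sum_{p\leq x}|Z_\psi(p)-\alpha(\psi)\log p|/(p-1)$.

Inequality \eqref{eq:main} determines $\alpha(\psi)$ uniquely, so that $\psi\mapsto\alpha(\psi)$ extends to a positive linear functional on bounded functions. If $|\psi|\leq1$ and $\psi$ vanishes on $[2,x]$, then $Z_\psi(n)=0$ for $n\leq x$, and \eqref{eq:main} gives $\alpha(\psi)\ll(\log x)^{-c}$. Therefore $\alpha(\psi)=\sum_\ell\alpha_\ell\psi(\ell)$, where the numbers $\alpha_\ell:=\alpha(\mathbf 1_{\{\ell\}})$ are nonnegative and summable.

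It remains to show that $\alpha_\ell>0$. Take $\psi=\mathbf 1_{\{\ell\}}$ and put $f(p):=Z_\psi(p)/\log p$. By Dirichlet's theorem we can fix a large $i$ such that $G:=\{r\leq z_i: r\equiv1\ ({\rm mod}\ \ell)\}$ satisfies $\sum_{r\in G}1/r\geq L_0$. On $G$ we have $f\geq1/Y_i$. The terms in \eqref{tele} are now nonnegative, so \eqref{hat} gives $f(p)\geq(1-4p^{-3/4})\me_pf(X_1)$. For large $i$ the product of the factors $1-4X_n^{-3/4}$ over $n<\tau_i$ is at least $1/2$, whence $f(p)\geq\frac12\me_pf(X_{\tau_i})$. By Theorem \ref{minor}, there are an admissible $R$ and $c_\ell>0$ such that $f(p)\geq c_\ell$ whenever $\Lambda_i^R(p)\leq\kappa$. By \eqref{adm}, the sum of $1/p$ over the primes $p\in\cB_{i'}$ with $\Lambda_i^R(p)>\kappa$ tends to $0$ as $i'\to\infty$. Thus $\sum_{p\leq x}Z_\psi(p)/p\geq(c_\ell-o(1))\log x$, and \eqref{D} gives $\alpha_\ell\geq c_\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
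(a) We recall the argument of \cite{Shapiro}. Let $\psi=\mathbf 1_{\{2\}}$. By \eqref{recZ} and the product formula for $\varphi$, $Z_\psi(n)-Z_\psi(\varphi(n))$ equals $1$ for even $n$ and $0$ for odd $n$. So $Z_\psi(n)$ is the number of even terms in the sequence $n,\varphi(n),\varphi(\varphi(n)),\ldots$ Since $\varphi(n)$ is even for $n\geq3$, we have $|k(n)-Z_\psi(n)|\leq1$, and Theorem \ref{main} applies.

(b) Let $F(p)$ be the number of prime chains ending at $p$. Then $F(p)=1+\sum_{r\mid p-1}F(r)$, where each prime $r$ is counted once. Hence $F(p)\leq Z_1(p)\leq3\log p$ and $|F(p)-F[p-1]|\leq1+3\log\sq(p-1)$. Apply Proposition \ref{general} to $F/3$ and use the prime number theorem. The constant $\beta$ is positive because the number of chains is of order $x$, by Theorem 2 in \cite{FKL}.
\end{proof}

\section{Proof of Theorem \ref{clt}}\label{sect:clt}

For integer $s\geq0$ put $\cP_s:=\{p: e^{s-1}<\log p\leq e^s\}$. For a function $g$ on the primes put
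$$\langle g\rangle_s:=\sum_{p\in\cP_s}\frac{g(p)}{p},\qquad\|g\|_s:=\langle g^2\rangle_s^{1/2},\qquad Tg(p):=g[p-1].$$
Note that $\langle1\rangle_s=1+O(e^{-s})$. The next lemma says that $T$ acts approximately as summation over the lower blocks.

\begin{lemma}\label{lem:T}
Let $M\geq1$. Assume that $0\leq g(r)\leq2\log r$ for all $r$ and that $\|g\|_h\leq M$ for all $h\leq s$. Put $I:=\sum_{h\leq s}\langle g\rangle_h$. Then
$$|\langle Tg\rangle_s-I|\ll M\qquad\text{and}\qquad\|Tg-I\|_s\ll M(s+1)^{1/2}.$$
\end{lemma}
\begin{proof}
We may assume that $s$ is large. Put $Y:=e^s$ and $D:=e^{Y/20}$. The quantity $Tg(p)$ is the sum of $g(r)$ over the prime powers $r^v$ dividing $p-1$. Split it as $T_1+T_2+T_3$, where $T_1$ corresponds to $r^v\leq D$, $T_2$ to $v=1$ and $r>D$, and $T_3$ to the remaining terms. On $\cP_s$ we have $T_3\leq2Y$. Dropping the condition that $p$ is prime gives $\langle T_3\rangle_s\ll Y^2D^{-1/3}$. So $\langle T_3\rangle_s$ and $\|T_3\|_s$ are bounded.

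For a class $y\leq2Y$, let $U_y(r)$ be the sum of $1/b$ over the $b$ of class $y$ for which $br+1$ is prime. By \eqref{BTlog}, $U_y(r)\ll1$ and $\sum_{r>D}U_y(r)/r\ll y/Y$. The range $D<r\leq e^Y$ meets only $O(1)$ of the sets $\cP_h$, and $T_2(p)$ has at most $20$ terms. By the Cauchy--Schwarz inequality,
$$\langle T_2\rangle_s\leq\sum_y\sum_{D<r\leq e^Y}\frac{g(r)U_y(r)}{r}\ll M\sum_y\Big(\frac yY\Big)^{1/2}\ll M,\qquad\|T_2\|_s^2\ll\sum_y\sum_{D<r\leq e^Y}\frac{g(r)^2U_y(r)}{r}\ll sM^2.$$

Finally, give $p\in\cP_s$ the probability $1/(p\langle1\rangle_s)$. By the Bombieri--Vinogradov theorem and partial summation, the probability that $d$ divides $p-1$ is $1/\varphi(d)+E(d)$, where $\sum_{d\leq D^2}|E(d)|\ll Y^{-10}$. Let $\tilde T_1$ be obtained from $T_1$ by replacing $p$ with a uniformly distributed reduced residue modulo $\lfloor D\rfloor!$. Each $d\leq D^2$ is the least common multiple of $O(Y)$ pairs of prime powers. Hence the first two moments of $T_1$ and $\tilde T_1$ differ by $O(Y^{-5})$. Distinct primes contribute independently to $\tilde T_1$, so that
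$$\me\tilde T_1=\sum_{r^v\leq D}\frac{g(r)}{\varphi(r^v)}=I+O(M),\qquad{\rm Var}\,\tilde T_1\ll\sum_{r\leq D}\frac{g(r)^2}{r}\leq(s+1)M^2.$$
Since also $\me\tilde T_1\ll Y$ and $\langle1\rangle_s=1+O(1/Y)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
Put $g_0:=1$ and $g_k:=Tg_{k-1}$, so that $N_k(n)=g_{k-1}[n]$. The product of the labels in any level below $p$ is at most $p$, whence $g_k(p)\leq2\log p$. Let $\bar t:=\lceil t\rceil$, and let $A:=C_5t^{1/2}$ for a large constant $C_5$. Put
$$V_k(s):=\binom{s+k}{k},\qquad M_k(s):=\sum_{i=0}^kA^iV_{k-i}(s).$$
Then $V_k(s)=\sum_{h\leq s}V_{k-1}(h)$, $M_k=V_k+AM_{k-1}$ and $\sum_{h\leq s}M_{k-1}(h)\leq M_k(s)$. The function $M_k$ plays the role of the error bound in Proposition 4.1 of \cite{IMS}. Since $V_{k-1}(\bar t)/V_k(\bar t)\leq k/t$,
\begin{equation}\label{Mk}
M_k(\bar t)\sim V_k(\bar t)\sim t^k/k!\quad\text{whenever }k=o(t^{1/2}).
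\end{equation}

\noindent {\sc Step 1}. We show by induction that, for $1\leq k\leq t^{1/2}$, $s\leq\bar t$ and a constant $C_6$,
\begin{equation}\label{ind}
|\langle g_k\rangle_s-V_k(s)|\leq C_6kM_{k-1}(s),\qquad\|g_k-V_k(s)\|_s\leq AM_{k-1}(s).
\end{equation}
Put $C_7:=\sup_s\|1\|_s\geq1$. The induction hypothesis gives $\|g_{k-1}\|_h\leq C_7M_{k-1}(s)$ for $h\leq s$, and this is also true for $k=1$. Apply Lemma \ref{lem:T} with $g=g_{k-1}$ and $M=C_7M_{k-1}(s)$. We have $|I-V_k(s)|\leq C_6(k-1)M_{k-1}(s)$ if $k\geq2$, and $|I-V_1(s)|\ll1$ if $k=1$. So the first inequality in \eqref{ind} holds if $C_6$ is large, and then the second holds if $C_5$ is large.

Since $g_{j-1}(p)\leq2\log p$, we have $\me N_j(\mathbf n)=\sum_{p\leq x}g_{j-1}(p)/p+O(1)$. By \eqref{ind} this equals $V_j(\bar t)+O(jM_{j-1}(\bar t))$, which is asymptotic to $t^j/j!$ by \eqref{Mk}.

\noindent {\sc Step 2}. Fix $u>0$ and put $k:=\lfloor ju\rfloor$ and $b_u:=j^{1/2}(k-1)!\,t^{1/2-k}$. Define $\psi_u(p):=b_uV_{k-1}(s)$ for $p\in\cP_s$. By the Tur\'an--Kubilius inequality, \eqref{ind} and \eqref{Mk},
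$${\rm Var}\big(b_uN_k(\mathbf n)-\psi_u[\mathbf n]\big)\ll b_u^2A^2\sum_{s\leq\bar t}M_{k-2}(s)^2\leq b_u^2A^2M_{k-2}(\bar t)M_{k-1}(\bar t)\ll\frac{jk}{t}\to0.$$
It therefore suffices to find the limit of $(\psi_u[\mathbf n]-\me\psi_u[\mathbf n])_{u>0}$. For $p\in\cP_s$,
$$(s/t)^{k-1}\leq(t/j)^{1/2}\psi_u(p)\leq((s+k)/t)^{k-1}.$$
As $k^2=o(t)$, it follows that $\max_{p\leq x}\psi_u(p)=O((j/t)^{1/2})$. Comparing sums with integrals we also obtain, for $u,u'>0$,
$$\sum_{p\leq x}\frac{\psi_u(p)\psi_{u'}(p)}{p}\to\frac1{u+u'},\quad x\to\infty.$$
The limit is the covariance of the Gaussian process in \eqref{eq:clt}.

Let $\Psi$ be a fixed linear combination of the functions $\psi_u$, and put $\lambda:=(t/j)^{1/4}$. The primes exceeding $x^{1/\lambda}$ contribute at most $\lambda\max_{p\leq x}|\Psi(p)|\to0$ to $\Psi[\mathbf n]$, and $o(1)$ to $\sum_{p\leq x}\Psi(p)^2/p$. The contribution of the remaining primes to $\Psi[\mathbf n]$ has mean $\sum_{p\leq x^{1/\lambda}}\Psi(p)/(p-1)+o(1)$. By Kubilius' theorem, their exponents may be replaced with independent geometric variables with means $1/(p-1)$. The resulting sum has variance $\sum_{p\leq x}\Psi(p)^2/p+o(1)$, and $\sum_{p\leq x}|\Psi(p)|^3/p\to0$. Lyapunov's central limit theorem and the Cram\'er--Wold device yield \eqref{eq:clt}.
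\end{proof}

\section{Appendix}

The following standard consequence of the large sieve is included because we need it uniformly in the dimension $k$.

\begin{lemma}\label{sieve}
Let $N\geq1$, $k\in\mn$ and $1\leq\zeta\leq N^{1/(8k)}$. For each prime $\ell\leq\zeta$, let $\nu(\ell)$ residue classes modulo $\ell$ be forbidden, where either $\nu(\ell)\leq k$ or $\nu(\ell)=\ell$. Then at most $6N\prod_{\ell\leq\zeta}(1-\nu(\ell)/\ell)$ integers in $(N,2N]$ avoid all forbidden classes.
\end{lemma}
\begin{proof}
We may assume that $\nu(\ell)<\ell$ for all $\ell\leq\zeta$. By the large sieve (Theorem 7.14 in \cite{IK}), the number in question is at most $3N/\Sigma$, where $\Sigma$ is the sum of $\prod_{\ell\mid d}\nu(\ell)/(\ell-\nu(\ell))$ over the squarefree $d\leq N^{1/2}$ composed of primes $\ell\leq\zeta$. Let $\mathbf d$ be a random squarefree integer which contains each prime $\ell\leq\zeta$ independently with probability $\nu(\ell)/\ell$. Then
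$$\Sigma=\mmp\{\mathbf d\leq N^{1/2}\}\prod_{\ell\leq\zeta}(1-\nu(\ell)/\ell)^{-1}.$$
Since $\me\log\mathbf d\leq k\sum_{\ell\leq\zeta}\log\ell/\ell\leq2k\log\zeta\leq\frac14\log N$, Markov's inequality shows that this probability is at least $1/2$.
\end{proof}

Three further classical results are used, only in Section \ref{sect:clt}. As before, $\mathbf n$ is uniformly distributed on $\{1,\ldots,x\}$.

\noindent {\it The Bombieri--Vinogradov theorem} (Chapter 17 in \cite{IK}). Let $\pi(x;d)$ be the number of primes $p\leq x$ with $d\mid p-1$. For every $A>0$, $\sum_{d\leq x^{1/3}}|\pi(x;d)-\pi(x)/\varphi(d)|\ll x(\log x)^{-A}$, with a constant depending on $A$.

\noindent {\it The Tur\'an--Kubilius inequality} (Chapter III.3 in \cite{Ten}). For every real function $h$ on the primes, ${\rm Var}\,h[\mathbf n]\ll\sum_{p\leq x}h(p)^2/p$.

\noindent {\it Kubilius' theorem} (see \cite{Ten99}). If $x\to\infty$ and $\lambda\to\infty$, then the total variation distance between $(v_p(\mathbf n))_{p\leq x^{1/\lambda}}$ and a vector of independent variables $G_p$ with $\mmp\{G_p\geq v\}=p^{-v}$, $v\geq0$, tends to $0$.

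\end{document}
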